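\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{main-theorem}[equation]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{subsec}[equation]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\Dv}{\mathbb{D}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Ci}{\mathbb{S}}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\GG}{\bb{G}}
\newcommand{\HH}{\bb{H}}
\newcommand{\TT}{\bb{T}}
\newcommand{\FF}{\bb{F}_4}
\newcommand{\Ghat}{\widehat{\GG}}
\newcommand{\SU}{\bb{SU}}
\newcommand{\SO}{\bb{SO}}
\newcommand{\PSO}{\bb{PSO}}
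\newcommand{\Sp}{\bb{Sp}}
\newcommand{\Spin}{\bb{Spin}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\cc}{$\scriptstyle\bullet$}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Rationality of real algebraic groups]
{Rationality of real algebraic groups\\ via Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected linear algebraic group over the field of real
numbers $\R$ is a rational variety over $\R$. The theorem covers all isogeny
types, and it covers the compact groups of types $\mathsf E_6$, $\mathsf E_7$,
$\mathsf E_8$, for which even stable rationality seems to have been unknown.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\begin{subsec}
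Let $\GG$ be a connected linear algebraic group over a field $k$ of
characteristic $0$. One calls $\GG$ \emph{rational} if its function field is
purely transcendental over $k$, and \emph{stably rational} if $\GG\times\Af^n$
is rational for some $n$. The model example is Cayley's parametrization of the
rotation group. Chevalley \cite{Chevalley} proved that $\GG$ is always
unirational, and that it is rational when $k$ is algebraically closed. Over
$p$-adic fields and number fields there are non-rational tori and non-rational
semisimple groups. Over suitable fields there are also non-rational simply
connected groups and non-rational adjoint groups; see Chernousov and Platonov
\cite{CP} and Merkurjev \cite{Merkurjev}. Here we solve the rationality problem
for $k=\R$.
\end{subsec}

\begin{subsec}
Real tori are rational, and the Bruhat decomposition reduces the problem over
$\R$ to compact groups. The rationality of $\SO_n$, $\SU_n$ and $\Sp_n$ is
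classical. Platonov and Chernousov \cite{PC} proved that the compact spinor
groups are rational. Chernousov proved that $\PSO_n$ is stably rational, and his
work gives the \emph{stable} rationality of the real semisimple groups
\emph{without compact factors of types} $\mathsf E_6$, $\mathsf E_7$,
$\mathsf E_8$; see \cite{Chernousov} and Th\u{a}\'ng \cite{Thang}. For the
arithmetic background of the problem see Platonov and Rapinchuk
\cite[Chapter 7]{PR}.

As far as we know, two questions remained open: whether the three compact groups
of type $\mathsf E$ are stably rational, and whether stable rationality can be
improved to rationality for an arbitrary almost direct product of simple groups.
Main Theorem \ref{t:main} answers both:
\begin{center}
\emph{every connected linear algebraic $\R$-group is rational over $\R$.}
\end{center}
The earlier rationality results just quoted are not used in the proof.
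\end{subsec}

\begin{subsec}
Borovoi and Timashev \cite{BT} computed $\Ho^1(\R,\GG)$ for semisimple groups of
all isogeny types by passing to the elements of order at most $2$ in a maximal
compact torus $\TT$. We start from the same finite group, but we replace $\R$ by
a function field $K$. Over $K$ a sum of squares need not be a square, and the
kernel of $\Ho^1(K,\TT)\to\Ho^1(K,\GG)$ is nontrivial even for compact $\GG$. Its
generic element is the torsor $\GG\to\GG/\TT$, whose base is rational. So the
problem is to understand this kernel.

We use two devices. The first handles isogenies. We show that a compact simply
connected group, with the action of its central involutions, is birational to a
product of an affine space and spheres of dimensions $2^a-1$ with antipodal
actions. All the corresponding quotients of such a product are rational.

The second device avoids any appeal to cancellation of affine factors. To a
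subgroup $\HH\subseteq\GG$ we attach the birational class $[\HH]$ of
$\GG/\HH\times\Af^{\dim\HH}$. Then $[\TT]$ is rational and $[1]$ is the class of
$\GG$. For $\mathsf E_8$ we join the two by a chain of subgroups of equal class,
passing through $\SU_8$, $\Sp_4$ and $\FF_4$. The chain exists because a certain
$5$-fold Pfister form is constant on the kernel above
(Proposition \ref{p:pfister}). This form was suggested by Semenov's degree $5$
invariant of $\mathsf E_8$; see \cite{Semenov} and Garibaldi and Semenov
\cite{GS}. We prove what we need about it directly.
\end{subsec}

\begin{subsec}
The article is arranged as follows.

Sections \ref{s:forms} and \ref{s:homog} are preliminary; they deal with
quadratic forms and with homogeneous spaces. In Section \ref{s:reduction} we
reduce the theorem to an equivariant statement about compact simply connected
simple groups. We prove this statement for the classical types in Sections
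\ref{s:unitary} and \ref{s:spin}, and for $\mathsf G_2$ and $\mathsf F_4$ in
Section \ref{s:F4}. Section \ref{s:pfister} studies the Galois cohomology of
compact $\mathsf E_8$. Its results are applied to $\mathsf E_6$ and
$\mathsf E_7$ in Section \ref{s:E67}, and to $\mathsf E_8$ in Section
\ref{s:E8}. Section \ref{s:main} contains the main theorem, and Section
\ref{s:examples} gives two examples.
\end{subsec}

\begin{subsec}{\bf Notation and conventions}
\begin{itemize}
\item[\cc] Varieties are geometrically integral and quasi-projective. Groups and
subgroups are algebraic and defined over $\R$.
\item[\cc] $X\sim Y$ means that $X$ and $Y$ are birational over the ground
field. We write $\Af^*$ for an affine space whose dimension is forced by the
context.
\item[\cc] $K$ is a formally real field containing $\R$, for instance the
function field of an $\R$-variety with a smooth real point.
\item[\cc] $\SO_n$, $\Spin_n$, $\SU_n$, $\Sp_n$, $\bb G_2$, $\FF$, $\bb E_6$,
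$\bb E_7$, $\bb E_8$ are the \emph{compact} groups. The group $\Sp_n$ has rank
$n$, and the exceptional groups are simply connected.
\item[\cc] $\Ci=\SO_2$ is the circle group.
\item[\cc] $Z(\GG)$ is the center of $\GG$, and $\bb S[2]$ is the $2$-torsion
subgroup of an abelian group $\bb S$.
\item[\cc] $\qf{a_1,\dots,a_n}$ is a diagonal quadratic or hermitian form, and
$n\qf1=\qf{1,\dots,1}$.
\item[\cc] $\pi_a=2^a\qf1$, and $D_a(K)$ is the set of nonzero values of $\pi_a$
over $K$.
\item[\cc] $\Sigma_a$ is the affine quadric $\pi_a(x)=1$, where $a\ge1$.
\end{itemize}
\end{subsec}

\section{Quadratic forms and the Rost invariant}\label{s:forms}

\begin{subsec}\label{ss:Q}
We write $I^n$ for the $n$-th power of the fundamental ideal of the Witt ring.
Besides Witt cancellation, we use the following facts, valid over all fields of
characteristic $0$; see Lam \cite{Lam} unless another source is given.
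\begin{enumerate}
\item[(Q1)] An affine quadric $q(x)=c$, with $q$ nondegenerate, $\dim q\ge2$ and
$c\ne0$, is rational if it has a rational point.
\item[(Q2)] (Pfister) A Pfister form $\varphi$ represents $c\neq0$ if and only if
$c\varphi\simeq\varphi$. Hence $D_a(K)$ is a group, and similar Pfister forms
are isometric.
\item[(Q3)] (Arason--Pfister) A nonzero anisotropic form in $I^n$ has dimension
at least $2^n$. In case of equality it is similar to a Pfister form.
\item[(Q4)] (Hoffmann \cite{Hoffmann}) An anisotropic form in $I^4$ of dimension
greater than $16$ has dimension at least $24$.
\item[(Q5)] (Springer) Over a complete discretely valued field with uniformizer
$t$ and residue characteristic $0$, let $\psi=\psi_0\perp t\psi_1$, where
$\psi_0,\psi_1$ are diagonal with unit entries. Then $\psi$ is anisotropic if and
only if both residue forms $\bar\psi_0,\bar\psi_1$ are. If $\psi\in I^n$, then
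$\bar\psi_0,\bar\psi_1\in I^{n-1}$. We call $\psi$ \emph{unramified} if
$\bar\psi_1$ is hyperbolic.
\item[(Q6)] (Milnor's exact sequence and induction on $n$) A Witt class over
$\R(x_1,\dots,x_n)$ that is unramified at every prime divisor of $\Af^n$ comes
from $\R$.
\end{enumerate}
\end{subsec}

\begin{lemma}\label{l:subform}
Let $Q$ be an anisotropic form similar to a Pfister form, and let $\rho$ be a
Pfister form. If $Q$ contains $\lambda(\rho\perp\qf c)$ as a subform, then it
contains $\lambda\rho\otimes\qf{1,c}$.
\end{lemma}

\begin{proof}
By (Q2), $\lambda Q$ is a Pfister form. Over the function field of
$\rho\otimes\qf{1,c}$ the neighbor $\rho\perp\qf c$ is isotropic, so $\lambda Q$
is hyperbolic there. Apply the Cassels--Pfister subform theorem
\cite[Chapter X, Section 4]{Lam}.
\end{proof}

\begin{subsec}\label{ss:herm}
Let $\Dv$ be one of $\R,\C,\Hq$, and let $d=\dim_\R\Dv$. Since $K$ is formally
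real, $\Dv\otimes K$ is a division algebra. A hermitian form $h$ over it has a
\emph{trace form} $q_h(v)=h(v,v)$, which is a quadratic form over $K$. By
Jacobson's theorem $q_h$ determines $h$; see \cite[Chapter 10, \S1]{Scharlau}. We
abbreviate $q_h(v)$ to $h(v)$. For nondegenerate $h'$ and $h$, let $\St(h',h)$ be
the variety of isometric embeddings of $h'$ into $h$. If $\Dv=\R$, we assume
that $h'$ has smaller rank than $h$.
\end{subsec}

\begin{lemma}\label{l:stiefel}
If $\St(h',h)$ has a $K$-point, then it is $K$-rational.
\end{lemma}

\begin{proof}
Write $h'=\qf c\perp h''$. The image of the first basis vector gives a map to
the quadric $h(v)=c$, which is rational by (Q1). The generic fiber is
$\St(h'',v^\perp)$, and it has a rational point by Witt cancellation. Use
induction on the rank of $h'$.
\end{proof}

\begin{subsec}\label{ss:R}
For a simply connected absolutely simple group $\GG$ we have the Rost invariant
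$r_\GG\colon\Ho^1(K,\GG)\to\Ho^3(K,\mathbb Q/\Z(2))$, which vanishes on the
neutral class. We need the following properties; see \cite[Part II]{GMS} and
\cite[\S\S31, 40]{KMRT}.
\begin{enumerate}
\item[(R1)] If $\GG'\to\GG$ has Dynkin index $j$, then $r_\GG$ restricts to
$j\,r_{\GG'}$. Under the twisting bijection defined by a cocycle $\xi$, the
invariant of the twisted group becomes $r_\GG-r_\GG(\xi)$; see
\cite[Lemme 7]{Gille}.
\item[(R2)] An $\SU_n$-torsor with hermitian form $h$ has zero invariant if and
only if $q_h-2n\qf1\in I^4$. The $\SU_2$-torsors are the quadrics
$\pi_2(x)=\kappa$ with $\kappa\in K^\times/D_2(K)$, and $r_{\SU_2}$ is an
injective homomorphism on this group of exponent $2$.
\item[(R3)] The invariant of an Albert algebra $J$ has a $2$-part $f_3(J)$ and a
$3$-part $g_3(J)$. The algebra is reduced if and only if $g_3(J)=0$. In this case
$f_3(J)$ and the coordinate octonion algebra of $J$ determine each other.
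\end{enumerate}
We also use Springer's theorem \cite[Theorem 5.8.1]{SV}: reduced Albert algebras
with isomorphic coordinate algebras and isometric quadratic trace forms are
isomorphic.
\end{subsec}

\section{Homogeneous spaces and Galois cohomology}\label{s:homog}

\begin{subsec}\label{ss:types}
Let $\HH$ be a subgroup of a connected group $\GG$. The fiber of
$\GG\to\GG/\HH$ over a $K$-point $x$ is an $\HH$-torsor, whose class we call the
\emph{type} of $x$. The types of $K$-points form the kernel of
$\Ho^1(K,\HH)\to\Ho^1(K,\GG)$; see Serre \cite[I.5.4]{Serre}. The \emph{generic
type} is the type of the generic point.

For an $\HH$-variety $W$, the generic fiber of $\GG\times^\HH W\to\GG/\HH$ is the
twist of $W$ by the generic type. In particular, if $\HH$ is connected and the
generic type is trivial, then
\begin{equation}\label{e:split}
\GG/\HH'\sim\GG/\HH\times\HH/\HH'\quad\text{for every }\HH'\subseteq\HH.
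\end{equation}
Since $\GG(\R)$ is Zariski dense in $\GG$, any $K$-point of $\GG/\HH$ can be
moved by $\GG(\R)$ into any given dense open subset. This does not change its
type.
\end{subsec}

\begin{definition}
The \emph{class} $[\HH]$ of a subgroup $\HH\subseteq\GG$ is the birational class
of the variety $\GG/\HH\times\Af^{\dim\HH}$.
\end{definition}

Subgroups conjugate under $\GG(\R)$ have the same class.

\begin{lemma}\label{l:zigzag}
Suppose that a variety $Y$ with $\dim Y\le\dim\GG$ has dominant maps to $\GG/\HH$
and to $\GG/\HH'$, both with rational generic fiber. Then $[\HH]=[\HH']$.
\end{lemma}

\begin{proof}
Both classes contain $Y\times\Af^{\dim\GG-\dim Y}$.
\end{proof}

\begin{lemma}\label{l:torsion}
Let $\TT\subseteq\GG$ be a compact torus and $\bb S\subseteq\TT$ any subgroup.
Then $[\bb S]=[\bb S[2]]$.
\end{lemma}

\begin{proof}
Let $X$ be the character lattice of $\TT$ and $K=\R(\GG/\TT)$. The $\Ci$-torsors
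over $K$ are the conics $\pi_1(x)=\kappa$ with $\kappa\in K^\times/D_1(K)$. So the
generic type is a homomorphism $\kappa\colon X/2X\to K^\times/D_1(K)$.

Let $X'\subseteq X$ be the character lattice of $\TT/\bb S$. Its image in $X/2X$
is the annihilator of $\bb S[2]$. Fix a basis $\chi_1,\dots,\chi_e$ of this
annihilator. Since $\mathrm{GL}_n(\Z)\to\mathrm{GL}_n(\Z/2)$ is onto, $X'$ has a
basis whose image is $\chi_1,\dots,\chi_e,0,\dots,0$. Therefore the generic fiber
of $\GG/\bb S\to\GG/\TT$ is the product of the conics $\pi_1(x)=\kappa(\chi_j)$
and a power of $\Ci$. The conics depend only on $\bb S[2]$, and $\Ci$ is
rational.
\end{proof}

\begin{subsec}\label{ss:iwasawa}
Let $\Ghat$ be a simply connected semisimple $\R$-group with a Cartan involution
$\theta$. Then $\bb C=\Ghat^\theta$ is compact and connected. Choose a maximal
split torus $\bb A$ inverted by $\theta$, and a minimal parabolic subgroup
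$\bb P_0\supseteq\bb A$ with unipotent radical $\bb N$. For a parabolic subgroup
$\bb P\supseteq\bb P_0$, the group $\bb L=\bb P\cap\theta(\bb P)$ is a Levi
subgroup of $\bb P$. The next lemma is an algebraic form of the Iwasawa
decomposition.
\end{subsec}

\begin{lemma}\label{l:iwasawa}
The variety $\bb C/\bb L^\theta$ is open in $\Ghat/\bb P$, hence rational. The
type of each of its $K$-points comes from $\Ho^1(K,\bb A[2])$. If $\bb P=\bb P_0$
and the point is $g\bb P_0$ with $g\in\Ghat(K)$, then
\[
\theta(g)^{-1}g\in\theta(\bb N)\,m\,\bb N\quad\text{for a unique }m\in\bb A(K),
\]
and the type comes from the torsor of square roots of $m$ in $\bb A$.
\end{lemma}

\begin{proof}
We have $\bb C\cap\bb P=\bb L^\theta$, and the Lie algebras of $\bb C$ and
$\bb P_0$ span that of $\Ghat$. So the orbit $\bb C/\bb L^\theta$ is open. The big
cell shows that $\Ghat/\bb P$ is rational.

Every $K$-point of the orbit is of the form $g\bb P$ with $g\in\Ghat(K)$; see
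\cite[20.5]{Borel}. As $\bb P(K)$ is Zariski dense in $\bb P$, we may take $g$ in
the open set $\bb C\bb P_0$. Over an algebraic closure we have
$\bb P_0=(\bb C\cap\bb P_0)\bb A\bb N$. Hence the $K$-subscheme
$\bb C\cap g\bb A\bb N$ of the fiber $\bb C\cap g\bb P$ is nonempty, and it is a
torsor under $\bb C\cap\bb A\bb N=\bb A[2]$. Finally, if $g=cau$ with
$c\in\bb C$, $a\in\bb A$, $u\in\bb N$, then
$\theta(g)^{-1}g=\theta(u)^{-1}a^2u$. Thus $m=a^2$ is unique, hence $K$-rational,
and $c\mapsto a$ identifies the two torsors.
\end{proof}

\section{Reduction to compact simply connected groups}\label{s:reduction}

\begin{subsec}\label{ss:Z}
Let $Z$ be a finite elementary abelian $2$-group. For $Z$-varieties, $\sim_Z$
denotes equivariant birationality; the action on a factor $\Af^*$ is always
trivial. Suppose that $Z$ acts generically freely on $Y$, and put $K=\R(Y)^Z$. Up
to $\sim_Z$, the variety $Y$ is determined by $K$ and the \emph{generic torsor}
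$\eta\in\Ho^1(K,Z)$. A character $\chi$ of $Z$ sends $\eta$ to a class
$\eta_\chi\in K^\times/K^{\times2}$.

Let $\Sigma_a(\chi)$ denote $\Sigma_a$ with $Z$ acting by the scalar $\chi$. Its
twist by $\eta$ is the quadric $\pi_a(x)=\eta_\chi$. The quotient
$\Sigma_a/\{\pm1\}$ is open in $\Pj^{2^a-1}$, and the class of this double cover
is $\pi_a(x)$, where $x$ is the vector of homogeneous coordinates. In particular,
$\eta_\chi\in D_a(K)$ whenever $Y$ has an equivariant rational map to
$\Sigma_a(\chi)$.
\end{subsec}

\begin{lemma}\label{l:twist}
With this notation, let $Y'\dashrightarrow Y$ be a dominant equivariant map. If
the generic fiber of $Y'/Z\dashrightarrow Y/Z$ is birational to the twist of a
$Z$-variety $W$ by $\eta$, then $Y'\sim_ZY\times W$ over $Y$. In particular, if
this fiber is rational, then $Y'\sim_ZY\times\Af^*$.
\end{lemma}

\begin{proof}
Both function fields are equivariantly isomorphic to $\R(Y')^Z\otimes_K\R(Y)$.
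\end{proof}

\begin{definition}
A $Z$-variety $Y$ is \emph{standard} if
\[
Y\sim_Z\Sigma_{a_1}(\chi_1)\times\dots\times\Sigma_{a_l}(\chi_l)\times\Af^*
\]
for some basis $\chi_1,\dots,\chi_l$ of the character group of $Z$ and some
$a_j\ge1$. A compact connected group $\GG$ is \emph{standard} if it is standard
for the action of $Z(\GG)[2]$ by translations.
\end{definition}

If $Z(\GG)[2]=1$, then ``standard'' means ``rational''. The circle $\Ci=\Sigma_1$
is standard, and a direct product of standard groups is standard.

\begin{lemma}\label{l:quotient}
If $Y$ is a standard $Z$-variety, then $Y/\Phi$ is rational for every subgroup
$\Phi\subseteq Z$.
\end{lemma}

\begin{proof}
Arrange that $a_1\le\dots\le a_l$. Let $Y_j$ be the product of the first $j$
spheres, and let $\Phi_j$ be the image of $\Phi$ in $\{\pm1\}^j$. It suffices to
show that $Y_j/\Phi_j\to Y_{j-1}/\Phi_{j-1}$ has rational generic fiber.

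If $(1,\dots,1,-1)\in\Phi_j$, then this fiber is $\Sigma_{a_j}/\{\pm1\}$.
Otherwise $\Phi_j\simeq\Phi_{j-1}$, and the restriction of $\chi_j$ to $\Phi$ is a
product of restrictions of some $\chi_i$ with $i<j$. The fiber is then
$\pi_{a_j}(x)=c$, where $c$ is a product of elements of the groups
$D_{a_i}\subseteq D_{a_j}$. It is rational by (Q2) and (Q1).
\end{proof}

\begin{proposition}\label{p:reduction}
Assume that all compact simply connected simple groups are standard. Then every
connected linear algebraic $\R$-group $\GG$ is rational.
\end{proposition}

\begin{proof}
By the Levi decomposition we may assume that $\GG$ is reductive. Let $\bb A$ be a
maximal split torus and $\bb L$ its centralizer. The big Bruhat cell gives
$\GG\sim\bb L\times\Af^*$, and Hilbert's Theorem 90 gives
$\bb L\sim\bb L/\bb A\times\bb A$. The connected reductive group $\bb L/\bb A$ is
anisotropic. So we may assume that $\GG$ is compact.

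Now $\GG=\GG'/\Phi$, where $\GG'$ is a product of circles and compact simply
connected simple groups, and $\Phi$ is finite and central. By Lemma
\ref{l:torsion} we have $\GG\sim\GG'/\Phi[2]$. Since $\GG'$ is standard, Lemma
\ref{l:quotient} applies.
\end{proof}

\section{Case of unitary and symplectic groups}\label{s:unitary}

\begin{subsec}\label{ss:frames}
Let $\Dv$ and $d$ be as in Subsection \ref{ss:herm}, and let $\St_j$ be the
variety of orthonormal $j$-frames in $\Dv^n$. Taking the last columns of a matrix
identifies $\SO_n$ and $\SU_n$ with $\St_{n-1}$, and $\Sp_n$ with $\St_n$. The
group $Z=\{\pm1\}$ acts on $\St_j$ by scalars; let $\chi$ be its nontrivial
character. The twist of $\St_j$ by $\lambda\in K^\times$ is the variety of
orthogonal $j$-frames whose vectors have norm $\lambda$.

Write $dn=2^am$ with $m$ odd, and \emph{assume that} $a\ge2$. Put $j_0=n-2^a/d$.
If $\lambda\in D_a(K)$, then the hermitian forms $n\qf\lambda$ and $n\qf1$ are
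isometric, because their trace forms are.
\end{subsec}

\begin{lemma}\label{l:column}
We have $\St_{j_0+1}\sim_Z\St_{j_0}\times\Sigma_a(\chi)$ over $\St_{j_0}$.
\end{lemma}

\begin{proof}
This is clear if $j_0=0$. Otherwise let $K=\R(\St_{j_0})^Z$, and let $\lambda$ be
the class of the generic torsor. Over $K$ we have $j_0$ orthogonal vectors of norm
$\lambda$. Let $q$ be the trace form of their orthogonal complement, so that
$\dim q=2^a$. In the Witt ring,
\[
q-\pi_a=(m-1)\,\qf{1,-\lambda}\otimes\pi_a\in I^{a+2},
\]
because $m-1$ is even. By (Q3) we get $q\simeq\pi_a$. The generic fiber of
$\St_{j_0+1}/Z\to\St_{j_0}/Z$ is the quadric $q(x)=\lambda$, which is therefore
the twist of $\Sigma_a(\chi)$. Apply Lemma \ref{l:twist}.
\end{proof}

\begin{proposition}\label{p:AC}
The groups $\SU_n$ and $\Sp_n$ are standard.
\end{proposition}

\begin{proof}
For $\SU_n$ with $n$ odd the center has odd order, and Lemma \ref{l:stiefel}
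suffices. For the other groups $\GG$ we have $Z(\GG)[2]=\{\pm1\}$ and $a\ge2$. We
claim that
\[
\GG\ \sim_Z\ \St_{j_0+1}\times\Af^*
\ \sim_Z\ \St_{j_0}\times\Sigma_a(\chi)\times\Af^*
\ \sim_Z\ \Sigma_a(\chi)\times\Af^*.
\]
The middle step is Lemma \ref{l:column}. It shows that the generic torsor of
$\St_{j_0+1}$, like that of $\Sigma_a(\chi)$, has class $\lambda\in D_a$. So
$n\qf\lambda\simeq n\qf1$ over both fields of invariants. The generic fiber of
$\GG/Z\to\St_{j_0+1}/Z$ is a variety of isometric embeddings, and it has a
rational point by Witt cancellation. The twist of $\St_{j_0}$ by the generic
torsor of $\Sigma_a(\chi)$ also has a rational point. Lemmas \ref{l:stiefel} and
\ref{l:twist} now give the first and the last step.
\end{proof}

\section{Case of spinor groups}\label{s:spin}

The rationality of $\Spin_n$ is due to Platonov and Chernousov \cite{PC}. We need
an equivariant refinement. Substitutions like the following one are familiar from
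the theory of Pfister neighbors; compare Ahmad and Ohm \cite{AO}. We write $|w|^2$
for the sum of the squares of the coordinates of $w$. On a projective space it
defines a rational function modulo squares.

\begin{lemma}\label{l:subst}
Let $k=2^{b-1}\ge2$ and $c\in D_b(K)$. There is a $K$-birational map
$\Pj^{k-1}\times\Pj^k\dashrightarrow\Pj^{2k-1}$, $(z,w)\mapsto x$, such that
$c\,|z|^2|w|^2=\pi_b(x)$ modulo squares.
\end{lemma}

\begin{proof}
Since $c\pi_b\simeq\pi_b$, we may take $c=1$. Use the charts
$z=(1,z_2,\dots,z_k)$ and $w=(w',1)$. By (Q2) there is an invertible matrix $M$
over $K(z)$ with $|Mw'|^2=|z|^2|w'|^2$. Put $x=(z,Mw')$.
\end{proof}

\begin{subsec}\label{ss:refl}
Let $n\ge3$, and define $b$ by $2^{b-1}<n\le2^b$. Let $\SO_i\subseteq\SO_n$ act on
the span of the first $i$ basis vectors $e_1,\dots,e_i$. For $w_i\in\Pj^{i-1}$,
let $r_i\in\SO_i$ be the product of the reflections in $w_i$ and in $e_i$. The map
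$w_i\mapsto r_ie_i$ is birational onto the unit sphere $\SO_i/\SO_{i-1}$. Hence
\[
(w_2,\dots,w_n)\longmapsto r_n\cdots r_2
\]
is a birational parametrization of $\SO_n$, in which the spinor norm is
$\sn=\prod_i|w_i|^2$. Apply Lemma \ref{l:subst} to $(w_k,w_{k+1})$, where
$k=2^{b-1}$, over the field generated by the other $w_i$. We obtain
\begin{equation}\label{e:sn}
\SO_n\sim\Pj^{2^b-1}\times\Af^*,\qquad \sn=\pi_b(x).
\end{equation}
\end{subsec}

\begin{proposition}\label{p:BD}
The group $\Spin_n$ is standard for $n\ge3$.
\end{proposition}

\begin{proof}
Let $\varepsilon$ generate the kernel of $\Spin_n\to\SO_n$, and put
$Z=Z(\Spin_n)[2]$. If $4\nmid n$, then $Z=\qf\varepsilon$, and \eqref{e:sn} is the
assertion.

Let $n=2^am$ with $m$ odd and $a\ge2$. Then $Z=\qf{\varepsilon,\omega}$, where
$\omega$ maps to $-1\in\SO_n$. Let $\chi$ and $\chi'$ be the characters with
kernels $\qf\varepsilon$ and $\qf\omega$. For every field $K$ they give connecting
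homomorphisms
\[
\delta,\delta'\colon\PSO_n(K)\to K^\times/K^{\times2}.
\]
Here $\delta$ is the multiplier of a similitude, and $\delta'$ restricts to $\sn$
on $\SO_n(K)$. By Subsection \ref{ss:Z} it suffices to prove that
\begin{equation}\label{e:PSO}
\PSO_n\sim\Pj^{2^a-1}\times\Pj^{2^b-1}\times\Af^*,\qquad
\delta=\pi_a(x),\quad\delta'=\pi_b(x').
\end{equation}

Lemma \ref{l:column} gives an equivariant map
$f\colon\SO_n\dashrightarrow\Sigma_a(\chi)$. It induces
$\PSO_n\dashrightarrow\Pj^{2^a-1}$, and $\delta=\pi_a(x)$ for this map. Let $F$ be
its generic fiber, defined over $K=\R(\Pj^{2^a-1})$. Normalize $x_1=1$ and put
$\lambda=\pi_a(x)$. The twist of $\SO_n$ by $\lambda$ is the variety of proper
similitudes with multiplier $\lambda$, and $F$ is the fiber of the twist of $f$
over the tautological $K$-point. By Lemma \ref{l:column}, $F$ is stable under right
multiplication by $\SO_{2^a-1}$, and $F/\SO_{2^a-1}$ maps birationally onto the
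twist of $\St_{j_0}=\SO_n/\SO_{2^a}$.

We choose a convenient similitude with multiplier $\lambda$. Write $\lambda=1+p$
and $E=K(\sqrt{-p})$. The form $\pi_a$ is divisible by $\qf{1,p}$, so $n\qf1$ is
the trace form of a hermitian form over $E$. Let $g_0$ be multiplication by
$1+\sqrt{-p}$. Its image in $\PSO_n$ comes from the one-dimensional torus
$R_{E/K}\mathbb G_m/\mathbb G_m$. A central extension of this torus by $\{\pm1\}$
is either split or the double cover by the norm one torus, whose connecting map is
the norm. Hence $\delta'(g_0)$ equals $1$ or $\lambda$. In both cases it lies in
$D_a(K)$.

Now $g_0^{-1}F\subseteq\SO_n$. Put $K_1=K(w_{2^a+1},\dots,w_n)$, the function field
of $\SO_n/\SO_{2^a}$ over $K$. The generic fiber of $g_0^{-1}F$ over this variety
is cut out by prescribing one more column. Since $\SO_{2^a}(K_1)$ is transitive on
unit vectors, $F$ is birationally parametrized by
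\[
g_0\,r_n\cdots r_{2^a+1}\,\rho\,g,\qquad g\in\SO_{2^a-1},
\]
for a fixed $\rho\in\SO_{2^a}(K_1)$. In these coordinates
\[
\delta'=\delta'(g_0)\sn(\rho)\cdot\sn(g)\cdot\prod_{i>2^a}|w_i|^2 .
\]
By \eqref{e:sn} for $\SO_{2^a-1}$ we may write $\sn(g)=\pi_a(y)$, where
$y\in\Pj^{2^a-1}$ is part of a system of birational coordinates. The factor
$\delta'(g_0)\sn(\rho)$ lies in $D_a(K_1)$, so a $K_1$-linear change of $y$ removes
it.

If $m=1$, then $b=a$ and \eqref{e:PSO} is proved. If $m\ge3$, then
$k=2^{b-1}>2^a$. So $w_k$ and $w_{k+1}$ are among the coordinates, and Lemma
\ref{l:subst} turns $\pi_a(y)\prod_{i>2^a}|w_i|^2$ into $\pi_b(x')$.
\end{proof}

\section{Case of $\mathsf G_2$ and $\mathsf F_4$}\label{s:F4}

\begin{subsec}
Let $\Oc$ be the real division octonion algebra, with norm $\nu=\pi_3$, and let
$J$ be the Albert algebra of hermitian $3\times3$ matrices over $\Oc$. Their
automorphism groups are $\bb G_2$ and $\FF$. Let $e_1,e_2,e_3\in J$ be the diagonal
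idempotents and $J_{ij}\simeq\Oc$ the off-diagonal Peirce spaces. We equip $J$ with
the form $q(a)=\frac12\tr(a^2)$. There is a chain
\[
\FF\supset\Spin_9\supset\Spin_8\supset\Spin_7\supset\bb G_2\supset\SU_2 ,
\]
obtained by fixing successively $e_1$, then $e_2$, then $1\in J_{12}$, then
$1\in J_{23}$, and finally $\Hq\subset\Oc$ pointwise. The quotient
$\Spin_9/\Spin_7$ is the unit sphere of $J_{12}\oplus J_{13}$, and
$\Spin_7/\bb G_2$ is the unit sphere of $J_{23}$. The subgroup $\SU_2$ has Dynkin
index $1$ in $\FF$.

Let $\bb V\simeq(\Z/2)^2$ be the center of $\Spin_8$. It acts on $J$ by conjugation
with diagonal sign matrices.
\end{subsec}

\begin{proposition}\label{p:F4}
The varieties $\bb G_2$, $\FF$, $\FF/\SU_2$ and $\FF/\bb V$ are rational.
\end{proposition}

\begin{proof}
The variety $\bb G_2/\SU_2$ consists of the orthonormal pairs of pure octonions, so
it is rational by Lemma \ref{l:stiefel}. The fiber of $\bb G_2$ over such a pair
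$(x,y)$ is the unit sphere in the orthogonal complement of $1,x,y,xy$. This
complement is $4\qf1$ by Witt cancellation. Thus $\bb G_2$ is rational.

Next we show that $\FF/\bb G_2$ is rational. The variety $\FF/\Spin_9$ of primitive
idempotents is birationally parametrized by
\[
p=c^{-1}vv^*,\qquad v=(1,x,y)^t,\quad x,y\in\Oc,\quad c=1+\nu(x)+\nu(y).
\]
For such $p$ over a field $K$ we have an orthogonal decomposition
\[
J_K=Kp\perp K(1-p)\perp J_9(p)\perp J_{16}(p),
\]
where $J_9(p)$ consists of the elements of trace $0$ annihilated by $p$, and
$J_{16}(p)$ is the $\frac12$-eigenspace of $p$. The derivative of the cubic norm of
$J$ in the direction $p$ is a quadratic form on $J_K$. Modulo its radical it equals
$\qf1\perp-J_9(p)$, as one sees for $p=e_1$. On the other hand, $cp=vv^*$ is
obtained from $e_1$ by two elementary transformations, and these preserve the cubic
norm. Hence $c\,(\qf1\perp-J_9(p))\simeq\qf{1,-1}\perp-\pi_3$, that is,
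\begin{equation}\label{e:J9}
J_9(p)\simeq\qf1\perp c\pi_3 .
\end{equation}

Over the function field of $\FF/\Spin_7$, the idempotent $p$ belongs to a frame
$p,p_2,p_3$. The corresponding space $J_{23}$ is the complement of the unit vector
$p_2-p_3$ in $J_9(p)$, so it is isometric to $c\pi_3$. Thus the generic fiber of
$\FF/\bb G_2\to\FF/\Spin_7$ is the quadric $\nu(z)=c$. In other words,
\[
\FF/\bb G_2\ \sim\ B\times_{\FF/\Spin_9}\FF/\Spin_7,\qquad
B=\{\nu(z)=1+\nu(x)+\nu(y)\}.
\]
The quadric $B$ is rational. The generic fiber over $B$ is the unit sphere of
$J_{16}(p)$. Over $\R(B)$ we have $J_9(p)\simeq9\qf1$ by \eqref{e:J9}, hence
$J_{16}(p)\simeq16\qf1$ by Witt cancellation. So $\FF/\bb G_2$ is rational.

By (R3), the map $\Ho^1(K,\bb G_2)\to\Ho^1(K,\FF)$ has trivial kernel. Now
\eqref{e:split} shows that $\FF$ and $\FF/\SU_2$ are rational.

Finally, apply Lemma \ref{l:iwasawa} to the real form $\Ghat=\mathsf E_{6(-26)}$
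and $\bb P=\bb P_0$. Here $\bb C=\FF$, $\bb L^\theta=\Spin_8$, and
$\bb A[2]=\bb V$. So $\FF/\Spin_8$ is rational, and its generic type comes from
$\bb V$. Therefore $\FF/\bb V\sim\FF/\Spin_8\times\PSO_8$, which is rational by
\eqref{e:PSO}.
\end{proof}

\section{A Pfister form attached to $\mathsf E_8$}\label{s:pfister}

\begin{subsec}\label{ss:lattice}
In this section $\GG=\bb E_8$, with maximal torus $\TT$. We identify roots with
coroots and realize the root lattice $\Lambda$ in the hyperplane $\sum x_i=0$ of
$\mathbb Q^9$. The roots are
\[
e_i-e_j\quad\text{and}\quad\pm e_{ijk},\qquad
e_{ijk}=e_i+e_j+e_k-\tfrac13(e_1+\dots+e_9),
\]
with distinct indices. As simple roots $\alpha_1,\dots,\alpha_8$ we take
$e_1-e_2,\dots,e_7-e_8,e_{678}$.

The roots $e_i-e_j$ define a homomorphism $\SU_9\to\GG$ of Dynkin index $1$, with
kernel $\mu_3$ of order $3$. It is injective on the subgroup $\SU_8$ acting on the
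first eight coordinates. The diagonal torus of $\SU_9$ maps onto $\TT$ with odd
degree. So $\TT[2]=\Lambda/2\Lambda$ is identified with the group of diagonal sign
matrices in $\SU_9$. Under this identification,
\begin{equation}\label{e:signs}
e_{ijk}(-1)=(3e_{ijk})(-1)\text{ has its signs $-1$ at the six places other than }
i,j,k.
\end{equation}
For the same reason, a class in $\Ho^1(K,\TT)$ is a tuple $(d_1,\dots,d_9)$ in
$K^\times/D_1(K)$ with product $1$. We attach to it the hermitian form
$\qf{d_1,\dots,d_9}$ over $\C\otimes K$.
\end{subsec}

\begin{proposition}\label{p:pfister}
Let $q$ be the trace form of the hermitian form attached to the type of a $K$-point
of $\GG/\TT$. Then there are $\lambda\in K^\times$ and a $4$-fold Pfister form
$\varphi$ such that
\[
q\simeq\qf{1,1}\perp\lambda\varphi\qquad\text{and}\qquad
\varphi\perp\lambda\varphi\simeq32\qf1 .
\]
\end{proposition}

\begin{proof}
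Isometries over the function field extend to a dense open subset. By Subsection
\ref{ss:types} it is therefore enough to treat the generic point.

The type is trivial in $\GG$, so $q-18\qf1\in I^4$ by (R1) and (R2). Hence the
$20$-dimensional form $\psi=q\perp\qf{-1,-1}$ lies in $I^4$. By (Q4) and (Q3), it is
Witt equivalent to $\lambda\varphi$ for some $4$-fold Pfister form $\varphi$. This
gives the first isometry. We shall show that $u=\varphi\perp\lambda\varphi$ is
constant.

Apply Lemma \ref{l:iwasawa} to $\Ghat=R_{\C/\R}\GG_\C$. Here $\bb C=\GG$,
$\bb L^\theta=\TT$, and $\bb A[2]=\TT[2]$. Let $N$ and $N^-$ be the opposite maximal
unipotent subgroups of $\GG_\C$. Then $K$ is the function field of the real affine
space $R_{\C/\R}N^-$. The generic type comes from the square roots of
\[
m=\prod_j\alpha_j(c_j),\qquad c_j(g)=\Delta_j(\theta(g)^{-1}g),\quad g\in N^-,
\]
where $\Delta_j$ is the regular function on $\GG_\C$ that extends the $j$-th
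fundamental weight and is invariant under $N^-\times N$.

The $\Delta_j$ are equations of the distinct components of the complement of the
big cell, so they are pairwise coprime. The complexification of $c_j$ is the
restriction of $\Delta_j$ to $NN^-$. Since $\TT_\C\times NN^-$ is open in $\GG_\C$,
and each $\Delta_j$ is an eigenfunction of $\TT_\C$, the polynomials $c_j$ are
pairwise coprime as well. Consequently, at a prime divisor of our affine space, the
number of $d_i$ with odd valuation is $0$, $2$ or $6$; the last case comes from
\eqref{e:signs}. Over the completion at this divisor, write
$\psi=\psi_0\perp t\psi_1$ as in (Q5). Both residue forms lie in $I^3$.

In the first two cases $\dim\psi_1\le4$, so $\bar\psi_1$ is hyperbolic by (Q3). Then
$\lambda\varphi$ has a diagonalization by units. So has $\varphi$, which is obtained
from $\lambda\varphi$ by scaling with one of these units. Thus $u$ is unramified.

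In the third case $\dim\psi_0=8$, $\dim\psi_1=12$, and $\psi_0$ represents $-1$. If
$\bar\psi_0$ is isotropic, then it is hyperbolic by (Q3). The anisotropic part of
$\psi$ then has dimension at most $12$, so $\psi$ and $\varphi$ are hyperbolic. If
$\bar\psi_0$ is anisotropic, then $\psi_0$ is a subform of the anisotropic part
$\lambda\varphi$ of $\psi$. So $\lambda\varphi$ represents $-1$, and
$\lambda\varphi\simeq-\varphi$. Either way $u$ is hyperbolic over the completion.

By (Q6), the Witt class of $u$ comes from $\R$. All $c_j$ equal $1$ at the origin,
so $K$ has an ordering in which they are all positive. At this ordering
$\lambda\varphi$ is positive definite, and hence so is $\varphi$. Thus $u$ has
signature $32$.
\end{proof}

\begin{corollary}\label{c:SU8}
Let $h$ be the hermitian form of an $\SU_8$-torsor over $K$ that becomes trivial in
$\GG$. Then $q_h$ is similar to a $4$-fold Pfister form $\varphi$, and
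$\varphi\perp q_h\simeq32\qf1$.
\end{corollary}

\begin{proof}
An orthogonal basis of $h$ reduces the torsor to the diagonal torus of $\SU_8$. The
resulting class in $\Ho^1(K,\TT)$ has hermitian form $h\perp\qf1$. Apply Proposition
\ref{p:pfister} and cancel $\qf{1,1}$.
\end{proof}

\begin{subsec}\label{ss:singular}
The group $\TT[2]=\Lambda/2\Lambda$ carries the quadratic form $(x,x)/2$ modulo $2$.
Its value on a sign matrix with $2j$ signs $-1$ is $j$ modulo $2$. The Weyl group
maps onto the orthogonal group of this form; see \cite[VI, \S4, Exercise 1]{Bourbaki}.
By Witt's theorem, totally singular subgroups of $\TT[2]$ of the same order are
conjugate under $\GG(\R)$. One such subgroup of order $4$ is generated by the
elements
\[
s=-1,\qquad y=\diag(-1,-1,-1,-1,1,1,1,1)\qquad\text{of }\SU_8 .
\]

By Dynkin \cite{Dynkin}, the subgroups of type $\mathsf F_4$ in $\GG_\C$ form one
conjugacy class. Such a subgroup has Dynkin index $1$ and centralizer of type
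$\mathsf G_2$, and the adjoint representation restricts to it as
$52+7\cdot26+14\cdot1$. Consider any embedding $\FF\subset\GG$. An involution in
$\bb V$ has traces $20$ and $-6$ in the representations of dimensions $52$ and $26$.
So its trace on $\operatorname{Lie}\GG$ is $-8$. The nonsingular elements of
$\TT[2]$ are the classes of roots, and they have trace $24$. As $\bb V$ lies in a
torus, we conclude that $\bb V$ is conjugate to $\qf{s,y}$ under $\GG(\R)$.
\end{subsec}

\begin{proposition}\label{p:kernel}
For any embedding $\FF\subset\bb E_8$, the map $\Ho^1(K,\FF)\to\Ho^1(K,\bb E_8)$ has
trivial kernel. The same holds for embeddings of $\FF$ into $\bb E_6$ and $\bb E_7$.
\end{proposition}

\begin{proof}
Let $J'$ be the Albert algebra of a class in the kernel. By (R1), $J'$ and $J_K$ have
the same invariants $f_3$ and $g_3$. By (R3), $J'$ is reduced with coordinate algebra
$\Oc_K$. So it is the twist of $J_K$ by a $\bb V$-torsor. Let
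$\gamma_1,\gamma_2,\gamma_3$ be the classes of this torsor under the three nontrivial
characters of $\bb V$. Their product is a square, and the off-diagonal Peirce spaces
of $J'$ carry the forms $\gamma_i\pi_3$.

Conjugate $\bb V$ to $\qf{s,y}$. This group acts on $\C^8$ by two distinct nontrivial
characters, each with multiplicity $4$. After renumbering, the induced $\SU_8$-torsor
has trace form $\qf{\gamma_1,\gamma_2}\otimes\pi_3$, which is similar to
$\qf{1,\gamma_3}\otimes\pi_3$. Corollary \ref{c:SU8} and cancellation give
$\qf{\gamma_1,\gamma_2,\gamma_3}\otimes\pi_3\simeq24\qf1$. By Springer's theorem,
$J'\simeq J_K$.

The last assertion follows from the inclusions $\bb E_6\subset\bb E_7\subset\bb E_8$.
\end{proof}

\section{Case of $\mathsf E_6$ and $\mathsf E_7$}\label{s:E67}

\begin{subsec}\label{ss:levi}
We apply Lemma \ref{l:iwasawa} to the real forms $\Ghat=\mathsf E_{7(-25)}$ and
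$\Ghat=\mathsf E_{8(-24)}$. Their maximal compact subgroups are
\[
\bb C=(\bb E_6\times\Ci)/\mu_3\qquad\text{and}\qquad
\bb C=(\bb E_7\times\SU_2)/\{\pm1\},
\]
respectively. The Satake diagrams \cite[Table 9]{OV} show that in each case there is
a parabolic subgroup with Levi subgroup $\bb L=\bb L'\cdot\bb S$. Here $\bb L'$ is the
simply connected group $\mathsf E_{6(-26)}$, and $\bb S$ is a central split torus of
dimension $1$ or $2$, respectively. The isogeny $\bb L'\times\bb S\to\bb L$ has odd
degree, so it is surjective on $\theta$-fixed points. Hence
$\bb L^\theta=\FF\times\bb S[2]$, and
\begin{equation}\label{e:flag}
\bb C/(\FF\times\bb S[2])\ \text{ is rational.}
\end{equation}
The subgroup $\FF$ lies in the factor $\bb E_6$ or $\bb E_7$ of $\bb C$.
\end{subsec}

\begin{proposition}\label{p:E6}
The group $\bb E_6$ is rational, hence standard.
\end{proposition}

\begin{proof}
Take $\Ghat=\mathsf E_{7(-25)}$. The torus $\bb S$ has weights $\pm1,\pm3$ in the
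$56$-dimensional representation. So $\bb S[2]$ is the center of $\Ghat$, and it lies
in $\Ci=Z(\bb C)$. Put $\GG=\bb E_6/\mu_3=\bb C/\Ci$. The variety \eqref{e:flag} is a
torsor over $\GG/\FF$ under the circle $\Ci/\bb S[2]$. This torsor is split by the
triple cover $\bb E_6/\FF$, and $\Ho^1(K,\Ci)$ has exponent $2$. So the torsor is
generically trivial, and $\GG/\FF\times\Af^1$ is rational.

The map $\Ho^1(K,\mu_3)\to\Ho^1(K,\bb E_6)$ is trivial, because it factors through
the cohomology of a compact torus, which has exponent $2$. Therefore
$\Ho^1(K,\bb E_6)\to\Ho^1(K,\GG)$ has trivial kernel. By Proposition \ref{p:kernel},
the generic type of $\GG/\FF$ is trivial. Thus
$\GG\sim\GG/\FF\times\FF\sim\GG/\FF\times\Af^{52}$ is rational. Finally,
$\bb E_6\sim\GG$ by Lemma \ref{l:torsion}.
\end{proof}

\begin{lemma}\label{l:E7}
Let $\SU_2\subset\FF\subset\bb E_7$ be as in Section \ref{s:F4} and Subsection
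\ref{ss:levi}. Then $\bb E_7/\SU_2$ is rational.
\end{lemma}

\begin{proof}
Take $\Ghat=\mathsf E_{8(-24)}$. The connected centralizer of $\bb L'$ is the split
group $\bb{SL}_3$, with maximal torus $\bb S$. Its $\theta$-fixed subgroup
$\bb Q\simeq\SO_3$ contains $\bb S[2]$ and commutes with $\FF$.

We claim that $\bb Q\not\subset\bb E_7$. The centralizer of $\FF$ in $\Ghat$ is a
noncompact group of type $\mathsf G_2$, so its $\theta$-fixed subgroup is $\SO_4$. The
three-dimensional normal subgroup of $\bb C$ is one of the two simple factors of this
$\SO_4$. If $\bb Q\subset\bb E_7$, then $\bb Q$ commutes with that factor and so
equals the other one. This is impossible, since both factors are simply connected.

Thus $\bb Q$ maps isomorphically onto $\bb C/\bb E_7\simeq\SO_3$, and multiplication
$\bb E_7\times\bb Q\to\bb C$ is an isomorphism of varieties. It identifies
\eqref{e:flag} with $\bb E_7/\FF\times\bb Q/\bb S[2]$. The second factor is rational
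by Lemma \ref{l:iwasawa} for $\bb{SL}_3$. So $\bb E_7/\FF\times\Af^3$ is rational. By
Propositions \ref{p:kernel} and \ref{p:F4},
\[
\bb E_7/\SU_2\sim\bb E_7/\FF\times\FF/\SU_2\sim\bb E_7/\FF\times\Af^{49}.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:E7}
Let $Z$ be the center of $\bb E_7$ and $\chi$ its nontrivial character. Then
$\bb E_7\sim_Z\Sigma_2(\chi)\times\Af^{130}$. In particular, $\bb E_7$ is standard.
\end{proposition}

\begin{proof}
The generator of $Z$ is the product of the elements $\alpha^\vee(-1)$ over three
pairwise orthogonal simple roots. So $Z$ is the center of a subgroup isomorphic to
$\SU_2$ and of Dynkin index $3$. Let $\xi_\lambda$ be the $\bb E_7$-torsor induced by
$\lambda\in\Ho^1(K,Z)$. By (R1) and (R2), its Rost invariant is $r_{\SU_2}(\lambda)$,
and $\xi_\lambda$ is trivial when $\lambda\in D_2(K)$.

The group $Z$ acts freely on the variety $Y=\bb E_7/\SU_2$ of Lemma \ref{l:E7}. Let
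$(\kappa,\lambda)$ be the generic type of $Y/Z=\bb E_7/(\SU_2\times Z)$. It is trivial
in $\bb E_7$. Twisting by the central cocycle $\lambda$ does not change the group, so
(R1) gives $r_{\SU_2}(\kappa)+r_{\SU_2}(\lambda)=0$. Hence $\kappa\equiv\lambda$
modulo $D_2$. The generic fiber of $\bb E_7/Z\to Y/Z$ is therefore the quadric
$\pi_2(x)=\lambda$. By Lemma \ref{l:twist}, $\bb E_7\sim_ZY\times\Sigma_2(\chi)$.

Now project to $\Sigma_2(\chi)$, whose generic torsor has class $\lambda'\in D_2$. The
twist of $Y$ by $\lambda'$ is $\xi_{\lambda'}/\SU_2\simeq Y$, which is rational. Apply
Lemma \ref{l:twist} once more.
\end{proof}

\section{Case of $\mathsf E_8$}\label{s:E8}

We return to $\GG=\bb E_8$ and the notation of Section \ref{s:pfister}. All classes
of subgroups are taken in $\GG$.

\begin{lemma}\label{l:entry}
The class $[\SU_8]$ is rational.
\end{lemma}

\begin{proof}
Put $\bb M=\TT\cdot\SU_8$ and $\HH=\SU_9/\mu_3$. The roots of $\SU_8$ are generated by
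simple roots of $\GG$. So Lemma \ref{l:iwasawa} for $R_{\C/\R}\GG_\C$ shows that
$\GG/\bb M$ is rational, and that its generic type comes from $\TT[2]$. We apply Lemma
\ref{l:zigzag} to
\[
Y=\GG/\bb M\times_{\GG/\HH}\GG/\SU_8,\qquad\dim Y=184+17<248 .
\]
The generic fiber over $\GG/\SU_8$ is a twist of $\HH/\bb M$. It is the variety of
non-isotropic lines in a hermitian space of rank $9$, and so it is rational.

The generic fiber over $\GG/\bb M$ is $\Sigma/\mu_3$, where $\Sigma$ is the quadric
$q(v)=1$ and $q$ is as in Proposition \ref{p:pfister}. That proposition shows that
$\Sigma$ has a rational point, so it is rational. Both $\Sigma$ and $\Sigma/\mu_3$ are
circle torsors over the variety of non-isotropic lines, and the class of the second is
three times the class of the first. Over the function field these classes are equal.
Hence $\Sigma/\mu_3\sim\Sigma$, and $[\SU_8]=[\bb M]$.
\end{proof}

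\begin{subsec}\label{ss:mix}
Consider the following tori in $\SU_8$:
\[
\bb U_2=\{\diag(z_1,z_2,z_3,1,z_1,z_2,z_3,1)\mid z_1z_2z_3=1\},\qquad
\bb U_1=\{z_3=1\}\subset\bb U_2 .
\]
Embed $\Sp_4$ into $\SU_8$ by identifying each consecutive pair of complex coordinates
with one quaternionic coordinate. Then $\Sp_4$ contains $s$, $y$ and
$\bb U_1=\{\diag(z,1,z,1)\}$. We treat two cases together:
\[
(\HH,\bb U,\Dv,k)=(\SU_8,\bb U_2,\C,4)\quad\text{or}\quad(\Sp_4,\bb U_1,\Hq,2).
\]
Thus $\HH$ acts on $\Dv^{2k}$. Put $\bb S=\bb U\times\qf{s,y}$ and
$\bb S'=\bb U\times\qf s$.

We shall remove $y$ from $\bb S$ by means of a circle that does not lie in $\HH$. The
roots $\beta=e_{567}$ and $\beta'=e_8-e_9$ are orthogonal. Both are trivial on
$\bb U_2$, and both take the value $-1$ at $s$. By \eqref{e:signs} we have
$\beta(-1)\beta'(-1)=y$. The two corresponding subgroups $\SU_2$ commute with each
other and with $\bb U_2$, and $s$ acts on each as conjugation by $\diag(i,-i)$. Let
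$\bb R$ be the circle $\SO_2\subset\SU_2$, embedded diagonally in their product. Then
$\bb R\cap\TT=\qf y$, the torus $\bb U$ centralizes $\bb R$, and $s$ inverts $\bb R$.

Consequently $\HH'=\bb R\rtimes\bb S'$ is a subgroup containing $\bb S$, and
$\HH'/\bb S'=\bb R$ is the circle $x^2+x'^2=1$. The group $\bb S$ acts on this circle
as follows: $\bb U$ acts trivially, and
\begin{equation}\label{e:action}
y\colon(x,x')\mapsto(-x,-x'),\qquad s\colon(x,x')\mapsto(x,-x').
\end{equation}
\end{subsec}

\begin{lemma}\label{l:mix}
In both cases of Subsection \ref{ss:mix} we have $[\bb S']=[\HH]=[\bb S]$.
\end{lemma}

\begin{proof}
Put
\[
Y=\GG/\bb S\times_{\GG/\HH'}\GG/\bb S'=\GG\times^{\bb S}\bb R,\qquad
\dim Y=248-\dim\bb U+1\le248 .
\]
The generic fiber of $Y\to\GG/\bb S'$ is the twist of $\bb R/\qf y$ by a group acting
through automorphisms. It is a one-dimensional torus, hence rational. For the first
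equality it remains to prove that the generic fiber $F$ of
$Y\to\GG/\bb S\to\GG/\HH$ is rational.

Let $K=\R(\GG/\HH)$, let $h$ be the hermitian form over $\Dv\otimes K$ given by the
generic type, and let $Q=q_h$. By Corollary \ref{c:SU8}, $Q$ is similar to a Pfister
form $\varphi$, and $\varphi\perp Q\simeq32\qf1$. In particular, $Q$ stays anisotropic
over all purely transcendental extensions of $K$. For any vector $w\neq0$ we have
$Q\simeq h(w)\varphi$, and the $\Dv$-span of $w$ has trace form $d\qf{h(w)}$. So we may
write $\varphi=d\qf1\perp\varphi'$, and Witt cancellation gives
\begin{equation}\label{e:perp}
w^\perp\simeq h(w)\varphi',\qquad Q\perp\varphi'\simeq(32-d)\qf1 .
\end{equation}
Here and below, orthogonality of vectors refers to $h$.

We have $F=(\xi\times\bb R)/\bb S$, where $\xi$ is the variety of orthonormal bases
$f_1,\dots,f_k,f_1',\dots,f_k'$ of $h$, of determinant $1$ if $\Dv=\C$. The element $y$
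changes the signs of the $f_i$, and $s$ changes the signs of all basis vectors. By
\eqref{e:action}, the vectors
\[
g_i=x'f_i,\qquad g_i'=xx'f_i'
\]
are invariant under $\qf{s,y}$. Their norms are $\lambda=x'^2$ and $\lambda'=x^2x'^2$.
Generically these norms determine $(x,x')$ up to four choices of signs, which
$\qf{s,y}$ permutes simply transitively. Thus $F$ is birational to the quotient by
$\bb U$ of the variety of orthogonal bases $(g_i,g_i')$ such that
\[
h(g_i)=\lambda,\qquad h(g_i')=\lambda',\qquad\lambda'=\lambda(1-\lambda)
\]
for some $\lambda$. If $\Dv=\C$, the determinant of the basis must equal
$\lambda^2\lambda'^2$. This condition determines $g_3'$ from the other vectors, and we
omit $g_3'$ in that case.

\emph{Step 1.} The torus $\bb U$ fixes $w=g_k$ and $w'=g_k'$. So $F$ maps to
\[
F_0=\{(w,w')\mid w\perp w',\ h(w')=h(w)(1-h(w))\}.
\]
Apply the first isometry of \eqref{e:perp} over $K(w)$. It shows that $F_0$ is
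birational to the quadric $Q(w)+\varphi'(w'')=1$. By the second isometry, this quadric
is rational.

\emph{Step 2.} We describe the generic fiber of $F\dashrightarrow F_0$ as a tower. The
torus $\bb U$ multiplies $g_i$ and $g_i'$ by the same scalar $z_i\in\Ci$. First choose
the complex line through $g_1$ in $\{w,w'\}^\perp$. These lines form the Weil
restriction of a projective space, which is rational. Over its function field, choose a
generator $v_1$ of the generic line, and write
\[
h(v_1)=c_1\lambda,\qquad g_1=v_1\zeta_1,\qquad v_1'=g_1'\zeta_1^{-1}.
\]
The vector $v_1'$ is $\bb U$-invariant. It runs over the quadric $h(v_1')=c_1\lambda'$
in $\{w,w',v_1\}^\perp$. Put $\rho=d\qf1\otimes\qf{1,\lambda\lambda'}$. Then $Q$
contains $\lambda(\rho\perp\qf{c_1})$, and by Lemma \ref{l:subform} it contains
$\lambda\rho\otimes\qf{1,c_1}$. By Witt cancellation our quadric has a rational point,
so it is rational. If $\Dv=\Hq$, the tower ends here, because $\bb U$ acts simply
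transitively on the possible values of $\zeta_1$.

If $\Dv=\C$, choose next the line through $g_2$ in $\{w,w',v_1,v_1'\}^\perp$, with a
generator $v_2$. Write $h(v_2)=c_2\lambda$ and $g_2=v_2\zeta_2$. The torus $\bb U$ acts
simply transitively on the possible pairs $(\zeta_1,\zeta_2)$. The remaining invariants
are the vectors $g_2'\zeta_2^{-1}$ and $g_3\zeta_1\zeta_2$. They define an isometric
embedding of $\qf{c_2\lambda',\,\lambda/(c_1c_2)}$ into $\{w,w',v_1,v_1',v_2\}^\perp$.
Lemma \ref{l:subform} now gives
$Q\simeq\lambda\rho\otimes\qf{1,c_1}\otimes\qf{1,c_2}$. So this complement is the
hermitian form $\qf{c_2\lambda',\,c_1c_2\lambda,\,c_1c_2\lambda'}$, and Lemma
\ref{l:stiefel} applies. We have proved that $F$ is rational, and hence that
$[\bb S']=[\HH]$.

\emph{Step 3.} The generic fiber of $\GG/\bb S\to\GG/\HH$ is $\xi/\bb S$. It maps to
the variety of pairs of one-dimensional $K$-subspaces $(Kf_k,Kf_k')$ with
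$f_k\perp f_k'$. This variety is birational to a projective bundle over a projective
space. Over its function field choose generators $w,w'$ of the two subspaces, with norms
$\lambda,\lambda'$. Multiply all $f_i$ by the scalar that takes $f_k$ to $w$, and all
$f_i'$ by the scalar that takes $f_k'$ to $w'$. This identifies the generic fiber with
the tower of Step 2, where no relation between $\lambda$ and $\lambda'$ was used. So
$\xi/\bb S$ is rational, and $[\bb S]=[\HH]$.
\end{proof}

\begin{proposition}\label{p:E8}
The group $\bb E_8$ is rational, hence standard.
\end{proposition}

\begin{proof}
Every element of $\bb U_2[2]\times\qf{s,y}$ has $0$, $4$ or $8$ signs $-1$, so this
group is totally singular. By Lemma \ref{l:torsion} and Subsection \ref{ss:singular},
the class of a subgroup of $\bb U_2\times\qf{s,y}$ therefore depends only on the order
of its $2$-torsion. Using this remark and Lemma \ref{l:mix} alternately, we get
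\[
[\SU_8]=[\bb U_2\times\qf s]=[\bb U_1\times\qf{s,y}]=[\Sp_4]
=[\bb U_1\times\qf s]=[\qf{s,y}]=[\bb V].
\]
By Lemma \ref{l:entry}, the variety $\GG/\bb V$ is rational. By Propositions
\ref{p:kernel} and \ref{p:F4},
\[
\GG\sim\GG/\FF\times\FF\sim\GG/\FF\times\FF/\bb V\sim\GG/\bb V.\qedhere
\]
\end{proof}

\section{Main theorem}\label{s:main}

\begin{main-theorem}\label{t:main}
Every connected linear algebraic group over $\R$ is a rational variety over $\R$.
\end{main-theorem}

\begin{proof}
Propositions \ref{p:AC}, \ref{p:BD}, \ref{p:F4}, \ref{p:E6}, \ref{p:E7} and \ref{p:E8}
show that all compact simply connected simple groups are standard. Apply Proposition
\ref{p:reduction}.
\end{proof}

\begin{corollary}
Let $\GG$ be a connected linear algebraic $\R$-group, and let $k$ be any field
containing $\R$, formally real or not.
\begin{enumerate}
\item[(i)] $\GG$ is covered by open subsets isomorphic to open subsets of a real affine
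space.
\item[(ii)] Any two points of $\GG(k)$ are $R$-equivalent.
\item[(iii)] $\GG(k)$ is dense in $\prod_v\GG(k_v)$ for any finite set of inequivalent
nontrivial absolute values $v$ of $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
The theorem gives one dense open subset as in (i). Any finite set of points can be
moved into it by an element of $\GG(\R)$. This proves (i), and it proves (ii) because
two points of an affine space lie on a line. Assertion (iii) follows in the same way
from weak approximation for the affine space.
\end{proof}

\section{Examples: half-spin groups and an almost direct product}\label{s:examples}

We follow the proof for two families of groups whose Galois cohomology is computed in
\cite{BT}.

\begin{subsec}
Let $n=2^am$ with $a\ge2$ and $m$ odd, and let $2^{b-1}<n\le2^b$. By \eqref{e:PSO}, the
compact half-spin group satisfies
\[
\Spin_n/\qf\omega\ \sim\ \Pj^{2^a-1}\times\Sigma_b\times\Af^* .
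\]
For $n=12$ this is $\Pj^3\times\Sigma_4\times\Af^{48}$, where $\Sigma_4$ is the sphere
of dimension $15$.
\end{subsec}

\begin{subsec}
Let $\GG=(\bb E_7\times\bb{SL}_{m,\Hq})/\mu_{2m}$, where a generator $\zeta$ of
$\mu_{2m}$ is embedded as $(-1,\zeta)$. The compact group $\bb L/\bb A$ in the proof of
Proposition \ref{p:reduction} is $(\bb E_7\times\SU_2^m)/\Phi$, where
$\Phi\subset\{\pm1\}^{m+1}$ consists of the sign vectors with product $1$. By
Proposition \ref{p:E7}, $\GG$ is birational to the product of an affine space and the
hypersurface
\[
\pi_2(x_0)=(1+|x_1|^2)\cdots(1+|x_m|^2),\qquad
x_0\in\Af^4,\quad x_1,\dots,x_m\in\Af^3 .
\]
Regard $x_0$ as a quaternion and $x_1,\dots,x_m$ as pure quaternions. The substitution
$x_0=u\,(1+x_1)\cdots(1+x_m)$ identifies the hypersurface birationally with
$\Sigma_2\times\Af^{3m}$.
\end{subsec}

\end{document}
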